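# Stable finite-time blow-up without radial symmetry for the wave kinetic and Boltzmann–Nordheim equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time blow-up for an open set of non-radial solutions of the wave kinetic equation of the cubic Schrödinger equation and of the bosonic Boltzmann–Nordheim equation, in dimensions three and two. The data have an arbitrarily weak singularity $|k|^{-\eta}$ and lie in a class where the equations are locally well posed. The critical Lebesgue norm diverges at the blow-up time, and the solution stays anisotropic at every scale. The mechanism is a cascade in which two thin perpendicular beams amplify a much smaller copy of themselves.

## 1. Introduction

Let $d\in\{2,3\}$, $m=d-1$ and $\hbar\in\{0,1\}$. We study nonnegative solutions $f(t,k)$, $k\in\mathbb R^d$, of
$$
\partial_t f=\iint\big[f'f'_*(\hbar+f+f_*)-ff_*(\hbar+f'+f'_*)\big]\,\delta(p\cdot q)\,dp\,dq, \tag{1.1}
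$$
where $f'=f(k+p)$, $f'_*=f(k+q)$ and $f_*=f(k+p+q)$. The four momenta are the vertices of a rectangle. Up to a rescaling of time, $\hbar=0$ gives the wave kinetic equation of the cubic Schrödinger equation. The case $\hbar=1$ is the Boltzmann–Nordheim equation for bosons, with the hard-sphere kernel when $d=3$. Blow-up for (1.1) is the kinetic description of the onset of Bose–Einstein condensation.

### Known results

For **radial solutions in dimension three**, Escobedo and Velázquez proved finite-time blow-up and condensation [5, 6, 7]; see also Lu [11] and Cai and Lu [3]. Staffilani and Tran treated general dispersion relations [14] and a finite-temperature model with two additional collision operators [16]. Luo and Liu recently extended the theory to further kernels [12]. This theory rests on a monotonicity formula for convex functions of the energy, which requires radial symmetry.

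**Without symmetry**, local well-posedness is due to Briant and Einav [2] for $\hbar=1$. For $\hbar=0$ it is due to Germain, Ionescu and Tran [8] and to Ampatzoglou and Léger [1], who cover weighted $L^r$ spaces for $2\le r\le\infty$. Li and Lu [10] constructed small global solutions for $\hbar=1$. Non-radial condensation is known for a different, three-wave model [15].

To my knowledge, no non-radial solution of (1.1) was known to blow up, and in dimension two no blow-up was known at all.

### The result

Fix $0<\eta\le 1/2$, write $\langle k\rangle=(1+|k|^2)^{1/2}$, and set
$$
\rho(k)=|k|^{-\eta}\langle k\rangle^{\eta-4}e^{-|k|},\qquad
[F]=\begin{cases}|F|,&d=3,\\ |F|+|k|\,|\nabla F|,&d=2.\end{cases}
$$
Let $X$ be the space of functions on $\mathbb R^d\setminus\{0\}$, Borel if $d=3$ and $C^1$ if $d=2$, with $\|F\|_X=\sup [F]/\rho<\infty$. Each nonnegative datum in $X$ has a unique maximal solution in $X$ (Proposition 2.2).

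For small $\varepsilon>0$ define two perpendicular beams
$$
S=S^1\cup S^2,\qquad S^i=\{1\le k_i\le2,\ |k_j|\le\varepsilon\text{ for }j\ne i\}.
$$
Let $S'$ be the set of points of $S$ at distance at least $\varepsilon^2$ from $\partial S$. Fix a smooth $\chi$ with $1_{S'}\le\chi\le1_S$ and $|\nabla\chi|\le10\varepsilon^{-2}$. Put
$$
\kappa=\varepsilon^{100/\eta},\qquad L_n=\kappa^n,\qquad a_n=\varepsilon^{-20}\kappa^{-m}L_n^{-\eta}\ \ (n\ge1),\qquad \phi_\varepsilon(k)=\sum_{n\ge1}a_n\chi(k/L_n).
$$
Then $\phi_\varepsilon\in X$ is compactly supported and smooth away from $0$, and $\|\phi_\varepsilon\|_{L^1}=O(\varepsilon^{80})$.

**Theorem 1.1.** *For every sufficiently small $\varepsilon$ there is $\sigma=\sigma(\varepsilon)>0$, with $\sigma\to0$ as $\varepsilon\to0$, such that the following holds. Let $f^{\rm in}\ge0$ satisfy*
$$
\|f^{\rm in}-\phi_\varepsilon\|_X\le\varepsilon^{-1},
$$
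*and let $f$ be the maximal solution of (1.1), defined on $[0,T)$.*

1. *(Blow-up.) $T\le\varepsilon$, and $\|f(t)\|_{L^r}\to\infty$ as $t\to T$ for every $r\in[\frac d{d-1},\infty]$.*
2. *(Final profile.) $f(t)$ converges pointwise and in $L^1$ to a function $f(T)$. Moreover,*
$$
f(t,k)\le C_\varepsilon|k|^{-m-2\sigma}e^{-|k|}\quad(t\le T),\qquad f(T,k)\ge c_\varepsilon|k|^{-m-\sigma}\quad\text{on }\bigcup_{n\ge1}L_nS'.
$$
3. *(Persistent anisotropy.) For all $t\le T$ and $n\ge1$, the beams $L_nS$ carry a fraction $1-O(\varepsilon^{1/2})$ of the mass in the shell $L_n/2<|k|<3L_n$.*

The space $L^{d/(d-1)}$ and the singularity $|k|^{-m}$ are critical for the scaling of the cubic terms. The solution therefore passes from a singularity far below critical to one above critical. Three consequences follow.

* For every $r<\infty$ there are compactly supported non-radial data in $L^r$ that blow up: take $\eta<d/r$. For $d=3$, $\hbar=0$, these solutions are the unique strong solutions of [1, 8].
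* Let $f^\circ\ge0$ be any element of $X$, for instance a Maxwellian of arbitrarily high temperature. For small $\varepsilon$, the datum $f^\circ+\phi_\varepsilon$ blows up, and so do all nearby nonnegative data. Stable blow-up is thus $L^1$-dense.
* Radial numerics in dimension three give a final profile $|k|^{-x}$ with $2.4<x<2.5$ [9, 13]. That behaviour is not universal in $X$, since exponents arbitrarily close to $2$ occur on open sets.

**What is not proved.** Our data are unbounded at the origin, and blow-up from bounded non-radial data remains open. There is no Dirac mass at time $T$, and we do not continue the solution beyond $T$.

### The mechanism

Two particles at $u$ and $v$ stimulate growth at $k$ when $(u-k)\perp(v-k)$. For $k$ near $0$, every pair $u\in S^1$, $v\in S^2$ is nearly resonant. The beams therefore amplify everything near $0$ almost $\varepsilon^{-1}$ times faster than they themselves evolve. They create very few stray particles there, because $S$ contains no right triangle with two long legs.

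The next pair of beams thus grows exponentially while keeping its shape, and then takes over. The total gains $N_n$ delivered by successive pairs satisfy $N_{n+1}\approx\Psi(N_n)$ for an explicit convex map $\Psi$. Blow-up occurs when they reach its unstable fixed point.

Cascades in which each scale triggers the next were used in fluid dynamics by Tao [17] and by Córdoba and Martínez-Zoroa [4]. We borrow that general idea. The proof below is self-contained.

Throughout, constants in $\lesssim$ and $O(\cdot)$ depend only on $\eta$, and $\varepsilon$ is small in terms of $\eta$. Note that $\kappa\le\varepsilon^{200}$.

## 2. Collision integrals and local theory

Define
$$
\mathcal T(F,G,H)(k)=\iint F(k+p)G(k+q)H(k+p+q)\,\delta(p\cdot q)\,dp\,dq,
$$
$$
\Gamma^+(F,H)=\mathcal T(F,H,1),\qquad\Gamma^-(F,H)=\mathcal T(F,1,H),
$$
$$
\gamma(F,H)=\Gamma^+(F,H)-\Gamma^-(H,F)-\Gamma^-(F,H),\qquad \nu(H)=\mathcal T(1,1,H)=\pi\!\int|v-k|^{d-2}H(v)\,dv.
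$$
Equation (1.1) reads
$$
\partial_tf=gf+Q,\qquad g=\gamma(f,f)-\hbar\nu(f),\qquad Q=\mathcal T(f,f,f)+\hbar\Gamma^+(f,f).
$$

Let $\Pi^+$ and $\Pi^-$ be the hyperplanes perpendicular to $u-k$ through $k$ and $u$ respectively. Let $\mathbb S_{kv}$ be the sphere with diameter $[k,v]$. The coarea formula gives the Carleman representations
$$
\Gamma^\pm(F,H)(k)=\int\frac{F(u)}{|u-k|}\Big(\int_{\Pi^\pm}H\Big)du,\qquad
\Gamma^-(F,H)(k)=\int\frac{H(v)}{|v-k|}\Big(\int_{\mathbb S_{kv}}F\Big)dv. \tag{2.1}
$$
On rectangles we have
$$
|k+p|^2+|k+q|^2=|k|^2+|k+p+q|^2,\qquad\text{hence}\qquad e^{-|k+p|-|k+q|}\le e^{-|k|}. \tag{2.2}
$$

The operator $\mathcal T$ commutes with translations and rotations. Dilating its arguments by $L$ dilates it by $L$ and multiplies it by $L^{2m}$. When $d=2$, let $Z$ denote either $k\cdot\nabla$ or $k^\perp\cdot\nabla$. Differentiating these symmetries gives
$$
Z\mathcal T(F,G,H)=\mathcal T(ZF,G,H)+\mathcal T(F,ZG,H)+\mathcal T(F,G,ZH)+c_Z\mathcal T(F,G,H), \tag{2.3}
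$$
with $c_Z\in\{0,2\}$.

We measure functions against the bumps $P_\lambda(k)=\lambda^{-m}\langle k/\lambda\rangle^{-4}$.

**Lemma 2.1.**

(a) *$\Gamma^\pm(P_\lambda,P_\mu)(k)\lesssim\min(1,\lambda/|k|,\mu/|k|)$, and $\Gamma^-(P_\lambda,P_\mu)\lesssim\mu/\lambda$.*

(b) *If $\lambda_1\le\lambda_2\le\lambda_3$, then for every order of the arguments*
$$
\mathcal T(P_{\lambda_1},P_{\lambda_2},P_{\lambda_3})(k)\lesssim P_{\lambda_3}(k)\min(1,\lambda_1/|k|).
$$

(c) *If $\lambda,\mu\le1\le|k|$, then $\Gamma^+(e^{-|\cdot|}P_\lambda,e^{-|\cdot|}P_\mu)(k)\lesssim\lambda\mu\langle k\rangle^{-4}e^{-|k|}$.*

*Proof.* (a) The integral of $P_\lambda$ over any hyperplane or sphere is $O(1)$, and
$$
\int P_\lambda(u)|u-k|^{-1}du\lesssim\min(1,\lambda/|k|).
$$
The first bound follows from (2.1) and the symmetry of $\Gamma^+$. For the second, use $\int_{\mathbb S_{kv}}P_\lambda\lesssim|v-k|/\lambda$ and $\int P_\mu\lesssim\mu$.

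(b) If $|k|\le\lambda_3$, bound $P_{\lambda_3}$ by its supremum and apply (a). Otherwise, by (2.2), some factor $P_{\lambda_j}$ is evaluated at a point of modulus at least $|k|/\sqrt2$, so it is $O(\lambda_j^{4-m}|k|^{-4})$. By (a), the other two factors contribute $O(\lambda_1/|k|)$ if $j\neq1$, and $O(\lambda_2/|k|)$ if $j=1$. In each case the product is $O(\lambda_3^{4-m}\lambda_1|k|^{-5})$.

(c) Write $u=k+p$ and $v=k+q$. By symmetry assume $|v|\ge|u|$. Then $P_\mu(v)\lesssim\mu\langle k\rangle^{-4}$ and $|u|+|v|\ge(|k|^2+|u+v-k|^2)^{1/2}$. Hence the integral of $e^{-|u|-|v|}$ over $v\in\Pi^+$ is $O(|k|e^{-|k|})$. The remaining integral in $u$ is $O(\lambda/|k|)$. ∎

A *solution* on $[0,T)$ is a Borel function with $\|f(t)\|_X$ locally bounded that satisfies the time-integrated equation for every $k\ne0$.

**Proposition 2.2.** *Each nonnegative $f^{\rm in}\in X$ has a unique maximal solution. It is nonnegative and conserves mass. If $T<\infty$, then $f/\rho$ is unbounded on $[0,T)\times(\mathbb R^d\setminus\{0\})$.*

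*Proof.* We have $\rho\asymp e^{-|k|}\sum_{j\ge0}2^{-j(m-\eta)}P_{2^{-j}}$. Lemma 2.1 and (2.2) give
$$
\Gamma^\pm(\rho,\rho)\lesssim1,\qquad\mathcal T(\rho,\rho,\rho)+\Gamma^+(\rho,\rho)\lesssim\rho. \tag{2.4}
$$
All collision integrals converge absolutely, so every solution conserves $M=\int f$ by the symmetries of the rectangle. By (2.3) and (2.4), the equation is a polynomial ODE in $X$, except when $d=3$ and $\hbar=1$.

In that case write $\nu(f)=\pi M|k|+\tilde\nu(f)$, where $|\tilde\nu(f)|\lesssim\|f\|_X$. Freeze $M$ at its initial value $M_0$, and solve by Picard iteration with the integrating factor $e^{-\pi M_0|k|t}$. The resulting solution satisfies $\dot M=\pi(M-M_0)\int|k|f$. So $M=M_0$, and it solves (1.1).

The same argument works in the norm $\sup|f|/\rho$, also with $f$ replaced by $|f|$ in $Q$. That modified equation has a nonnegative solution, so $f\ge0$ by uniqueness. Finally, for $d=2$ the equation for $Zf$ is linear in $Zf$. Hence $\|f\|_X$ stays bounded as long as $f/\rho$ does. ∎

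## 3. Locality of the growth rate

For functions living at very different scales, the gain and loss terms in $\gamma$ cancel to leading order.

**Lemma 3.1.** *If $\mu\le\lambda$, $[F]\le P_\lambda$ and $[H]\le P_\mu$, then*
$$
[\gamma(F,H)](k)\lesssim\Big(\frac{\mu}{\max(\lambda,|k|)}\Big)^{1/4},\qquad
\big[\gamma(F,H)-\gamma(F,H)(0)\big](k)\lesssim\Big(\frac{|k|}{\lambda}\Big)^{1/6}.
$$

*Proof.* Write $\gamma(F,H)=I_1-I_2-I_3$, where $I_j=\iint F(u)H(v)\delta(\Phi_j)\,du\,dv$ and
$$
\Phi_1=(u-k)\cdot(v-k),\qquad\Phi_2=(v-k)\cdot(u-v),\qquad\Phi_3=(u-k)\cdot(v-u).
$$
Put $s=\mu+|k|$. Lemma 2.1(a) gives
$$
|I_j|\lesssim\mu/s,\qquad|I_3|\lesssim\mu/\lambda. \tag{3.1}
$$

*Dimension three.* Each phase is $u\cdot v$ plus a function of $u$ plus a function of $v$. By Plancherel,
$$
\Big|\iint F(u)H(v)e^{i\tau\Phi_j}\,du\,dv\Big|\lesssim|\tau|^{-3/2}\|F\|_2\|H\|_2\lesssim|\tau|^{-3/2}(\lambda\mu)^{-1/2}.
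$$
Also $I_j=\frac1{2\pi}\int d\tau\iint FHe^{i\tau\Phi_j}$. Indeed, for $F,H\in C_c$ the push-forward of $FH\,du\,dv$ under $\Phi_j$ has a continuous density, obtained by shifting the hyperplanes in (2.1). Its Fourier transform is integrable, so Fourier inversion applies. The general case follows by dominated convergence.

Suppose two such phases differ by $\alpha(u)+\beta(v)$, where $\|\alpha F\|_2\lesssim\theta\lambda^{-1/2}$ and $\|\beta H\|_2\lesssim\theta\mu^{-1/2}$. Then the corresponding integrals differ by at most a constant times
$$
(\lambda\mu)^{-1/2}\int|\tau|^{-3/2}\min(1,\theta|\tau|)\,d\tau\lesssim\Big(\frac{\theta}{\lambda\mu}\Big)^{1/2}. \tag{3.2}
$$
Since $\Phi_1-\Phi_2=|v-k|^2$, we may take $\theta=s^2$. Thus
$$
|I_1-I_2|\lesssim\min\big(s/\sqrt{\lambda\mu},\ \mu/s\big)\le(\mu/\lambda)^{1/4}.
$$
With (3.1) this proves the first bound, which implies the second when $|k|\ge\mu$.

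For $|k|\le\mu$, compare each phase at $k$ with the same phase at $0$. Now (3.2) applies with $\theta=|k|\lambda$. So $|\gamma(F,H)(k)-\gamma(F,H)(0)|$ is at most a constant times
$$
\min\big((|k|/\mu)^{1/2},(\mu/\lambda)^{1/4}\big)\le(|k|/\lambda)^{1/6}.
$$

*Dimension two.* First consider $F$ supported in $\lambda/2\le|u|\le2\lambda$ with $|F|\le\lambda^{-1}$. Call $F$ regular if also $|\nabla F|\le\lambda^{-2}$. Let $H$ be of the same kind at scale $\mu$. We claim that if at least one of the two is regular, then
$$
|\gamma(F,H)(k)|\lesssim\big(\mu/\max(\lambda,|k|)\big)^{1/3}. \tag{3.3}
$$
By (3.1) we may assume $s\le\lambda/100$.

If $F$ is regular, fix $v$. Then $I_1-I_2$ compares the integrals of $F$ over two parallel lines at distance $|v-k|$. These differ by $O(|v-k|/\lambda)$, so $|I_1-I_2|\lesssim\mu/\lambda$.

If $H$ is regular, fix $u$. Then $I_1-I_2$ compares the integrals of $H$ over the circle $\mathbb S_{ku}$ and over its tangent line at $k$. Parametrize both by arclength from $k$. The parameters for which either point lies in the support of $H$ form a set of length $O(\mu)$. There the two points are $O(s^2/\lambda)$ apart. So $|I_1-I_2|\lesssim s^2/(\lambda\mu)$.

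In both cases $|\gamma(F,H)|\lesssim\min(s^2/(\lambda\mu),\mu/s)\le(\mu/\lambda)^{1/3}$, which proves (3.3).

If both functions are regular, (2.3) shows that $Z\gamma(F,H)$ also satisfies (3.3). Translation invariance gives $|\nabla\gamma(F,H)|\lesssim\mu^{-1}(\mu/\lambda)^{1/3}$. Both bounds of the lemma follow for such $F$ and $H$.

In general, a smooth dyadic partition writes $F$ and $H$ as sums of regular pieces at scales $2^a\lambda$ and $2^b\mu$, with coefficients $O(2^{-|a|})$ and $O(2^{-|b|})$. Passing to these scales, reordered if necessary, increases the two bounds by at most $2^{(|a|+|b|)/2}$. Summing over $a,b\in\mathbb Z$ completes the proof. ∎

## 4. Two perpendicular beams

Let $\Sigma_h^i$ be the $h$-neighbourhood of the segment $[1,2]e_i$, and let $\Sigma_h=\Sigma_h^1\cup\Sigma_h^2$. Note that $S\subset\Sigma_{2\varepsilon}$.

**Lemma 4.1.** *For small $h$ and $\varepsilon$ the following hold.*

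(a) *If three vertices of a rectangle lie in $\Sigma_h$, the fourth lies in $\Sigma_{21h}$.*

(b) *We have $\Gamma^\pm(1_{\Sigma_h^i},1_{\Sigma_h^j})(k)\lesssim h^{2m-0.2}$, unless the sign is $+$, $i\ne j$ and $|k|\le1/2$. In this exceptional case the bound is $O(h^{2m-1})$, and the fourth vertex $k+p+q$ has modulus greater than $1/2$.*

(c) *With $c_0=4^{m}\iint_{[1,2]^2}\max(x,y)^{-1}dx\,dy$,*
$$
\sup_k\Gamma^+(1_S,1_S)(k)\le\varepsilon^{2m-1}(c_0+C\varepsilon^{1/2}),\qquad\Gamma^+(1_{S'},1_{S'})(0)\ge\varepsilon^{2m-1}(c_0-C\varepsilon).
$$

*Proof.* (a) Let $a$ be the middle one of the three vertices, say $a\in\Sigma_h^1$, and let $a',a''$ be its neighbours. Each of $a'-a$ and $a''-a$ is within $2h$ of a multiple of $e_1$, or of a vector $-xe_1+ye_2$ with $x,y\in[1,2]$. The lines spanned by two such vectors make an angle at most $\arctan2<64^\circ$.

If both sides were longer than $20h$, their lines would make an angle at most $64^\circ+2\arcsin\frac1{10}<90^\circ$. So one side has length at most $20h$, and $a'+a''-a$ is within $20h$ of $a'$ or $a''$.

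(b) Suppose first that $i=j=1$. A hyperplane with unit normal $n$ meets $\Sigma_h^1$ in measure $O(\min(h^m/|n_1|,h^{m-1}))$. Write $u=(u_1,\tilde u)$. The integrand in (2.1) is then at most a constant times
$$
\Big(\frac{h^m}{|u_1-k_1|}\Big)^{0.9}\Big(\frac{h^{m-1}}{|\tilde u-\tilde k|}\Big)^{0.1}.
$$
Its integral over $u\in\Sigma_h^1$ is $O(h^{2m-0.2})$.

By symmetry it remains to treat $u\in\Sigma_h^1$, $v\in\Sigma_h^2$. The phases are
$$
\Phi^+=(u-k)\cdot(v-k),\qquad\Phi^-=(u-k)\cdot(v-u).
$$
Integrating out the delta function in $v_2$, or in $u_1$, gives
$$
\Gamma^\pm\lesssim h^{2m}/|k_2|\ \text{ if }|k_2|\ge2h,\qquad\Gamma^+\lesssim h^{2m}/|k_1|\ \text{ if }|k_1|\ge2h. \tag{4.1}
$$
If $d=3$ and $|k_3|\ge h^{-0.8}$, integrating in $v_3$ gives $O(h^{3.8})$. We may therefore assume $|k_2|\le0.01$ and, if $d=3$, $|k_3|\le h^{-0.8}$.

Then $\Phi^-=(u_1-k_1)(v_1-u_1)+E$, where $E$ is independent of $u_1$ and $|E|\le0.03$. At a zero we have $|u_1-k_1|\le0.04$, so $|\partial_{u_1}\Phi^-|\ge0.9$. Hence $\Gamma^-\lesssim h^{2m}$.

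For $\Gamma^+$, (4.1) lets us assume also that $|k_1|\le0.01$. If $|k|>1/2$, then $d=3$ and $|k_3|>0.49$, so $\Phi^+>0$ and the integral vanishes. In the exceptional case $|k|\le1/2$, (2.1) gives $O(h^m\cdot h^{m-1})$, and $|u+v-k|\ge\sqrt2-2h-\frac12>\frac12$.

(c) The terms with $i=j$ are negligible by (b). So are the terms with $i\neq j$ when $\max(|k_1|,|k_2|)\ge\varepsilon^{1/2}$, by (4.1). Otherwise write
$$
\Phi^+=xv_1+yu_2+z,\qquad x=u_1-k_1,\quad y=v_2-k_2,
$$
where $z$ does not depend on $v_1$ or $u_2$. Then
$$
\iint_{[-\varepsilon,\varepsilon]^2}\delta(xv_1+yu_2+z)\,dv_1\,du_2\le\frac{2\varepsilon}{\max(x,y)},
$$
with equality if $|z|\le\varepsilon|x-y|$. Integrating the other variables and counting both orders of the beams gives the upper bound.

For the lower bound, repeat the computation on $S'$ at $k=0$. There $z=u_3v_3$, or $z=0$ if $d=2$. So equality holds whenever $|x-y|\ge\varepsilon$. ∎

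## 5. The cascade

Let $f$ be the solution in Theorem 1.1.

### Amplitudes

Fix a smooth, radially nonincreasing $\psi$ that equals $1$ for $|k|\le1$ and $0$ for $|k|\ge2$. Let $\psi_0=1$ and $\psi_n=\psi(\kappa^{m/4}k/L_n)$ for $n\ge1$. Split $f$ into generations:
$$
f=\sum_{n\ge0}f_n,\qquad f_n=(\psi_n-\psi_{n+1})f.
$$
Put $a_0=\kappa^ma_1=\varepsilon^{-120}$, and note that $a_{n+1}/a_n=\varepsilon^{-100}$ for $n\ge1$. Define
$$
\alpha_n=\sum_{i,j<n}\gamma(f_i,f_j)(0),\qquad A_n=a_n\exp\int_0^t\alpha_n,\qquad Y_n=L_n^mA_n,\qquad R_n=\varepsilon^{2m-1}Y_n^2.
$$
Let $N_0=0$ and $N_n(t)=c_0\int_0^tR_n$ for $n\ge1$. We will see that $A_n$ is essentially the amplitude of the $n$-th pair of beams, and $N_n$ is the total gain it delivers.

Set
$$
\vartheta=\kappa^{2(m-\eta)},\qquad\Psi(N)=\tfrac\vartheta2(e^{2N}-1).
$$
The convex map $\Psi$ has a unique positive fixed point $N_*$, and $N_*\asymp\log(1/\varepsilon)$.

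### The barrier

Write $f=b+w$, where $b=\phi_\varepsilon\exp\int_0^tg$. Then
$$
\partial_tw=gw+Q,\qquad w(0)=f^{\rm in}-\phi_\varepsilon. \tag{5.1}
$$
Let $h_j=2\cdot21^j\varepsilon$ and $J=\lceil400/\eta\rceil$, so that $\varepsilon^{J/2}\le\kappa^2$. The slow broadening of the beams is controlled by
$$
\Theta=\sum_{j=1}^J\varepsilon^{j/2}1_{\Sigma_{h_j}},\qquad\bar\Theta=\Theta+1_{\Sigma_{h_0}}.
$$
Put $\Theta_n=\Theta(k/L_n)$, $\bar\Theta_n=\bar\Theta(k/L_n)$, $S_n=L_nS$ and $B_n=\langle k/L_n\rangle^{-4}$. Thus $A_nB_n=Y_nP_{L_n}$. Define the shells
$$
\Omega_0=\{|k|>1/2\},\qquad\Omega_n=\{L_n/2<|k|\le L_{n-1}/2\}\quad(n\ge1).
$$
Finally, with $\beta_{-1}=0$ and $\beta_n=\varepsilon^{10}\kappa^mA_{n+1}$, let
$$
W_n=A_n\Theta_n+\beta_{n-1}+\varepsilon^{0.4}\beta_nB_n.
$$

The quantity $R_0$ is constant. Set $t_0=\varepsilon^{-0.1}/R_0\le\varepsilon^{236}$. Our bootstrap hypotheses, for all $n\ge0$, are:

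* **(H1)** $b\le2A_n$ on $S_n$, and $|w|\le e^{-|k|}W_n$ on $\Omega_n$.
* **(H2)** $\varepsilon^{-99}\le A_{n+1}/A_n\le\varepsilon^{-1}\kappa^{-m}$.
* **(H3)** $N_n\le N_*+2$.
* **(H4)** If $d=2$, then $|Zb|\le\varepsilon^{-3}A_n$ on $S_n$, and $|Zw|\le\varepsilon^{-3}e^{-|k|}W_n$ on $\Omega_n$.

**Proposition 5.1.** *Hypotheses (H1)–(H4) hold on $[0,\min(T,t_0))$.*

*Proof.* Since $\beta_{n-1}(0)=\varepsilon^{-10}L_n^{-\eta}$ for $n\ge1$, we have
$$
[w(0)]\le\varepsilon^{-1}\rho\lesssim\varepsilon^9e^{-|k|}W_n(0)\quad\text{on }\Omega_n,\ n\geq 0. \tag{5.2}
$$
So the hypotheses hold at $t=0$. Assume they hold on $[0,t_1]$, where $t_1<\min(T,t_0)$. We will improve each of them.

Unmarked time integrals are over $[0,t_1]$. By (H2), (H3) and Cauchy–Schwarz,
$$
\kappa^mA_n\le\beta_n\le\varepsilon^9A_n,\qquad\int R_n\le\varepsilon^{-0.1},\qquad\int Y_iY_j\le\varepsilon^{-3.1}. \tag{5.3}
$$
By (H1),
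$$
f\lesssim e^{-|k|}\sum_{l\ge0}U_l,\qquad U_l=A_l\bar\Theta_l+V_l,\qquad V_l=\beta_l\big(1_{|k|\le L_l/2}+\varepsilon^{0.4}B_l\big), \tag{5.4}
$$
and $U_l\lesssim Y_lP_{L_l}$.

**Step 1: one generation.** Let $b_n=b1_{S_n}$, so that $b_0=0$. The support of $f_n$ lies in $\Omega_n\cup\Omega_{n+1}$. On it we have $\Theta_{n+1}=0$, $B_{n+1}\le\kappa^m$ and, if $n\ge1$, $B_n\gtrsim\kappa^m$. Hence (H1), (H2) and (5.3) give
$$
|f_n-b_n|\lesssim A_n(\Theta_n+\varepsilon^8B_n). \tag{5.5}
$$
If $d=2$, (H4) gives likewise
$$
|Zf_n|\lesssim\varepsilon^{-3}A_n(\bar\Theta_n+\varepsilon^8B_n). \tag{5.6}
$$
In particular $f_n\lesssim Y_nP_{L_n}$ and $[f_n]\lesssim\varepsilon^{-3}Y_nP_{L_n}$.

Put $\gamma_n=\gamma(f_n,f_n)$ and $\gamma_{-1}=0$. Since $\Theta\lesssim\varepsilon^{1/2}1_{\Sigma_{h_J}}$, Lemmas 2.1(a) and 4.1(b) give
$$
|\gamma_n-\Gamma^+(b_n,b_n)|\lesssim\varepsilon^{1/2}R_n\ \text{ everywhere},\qquad|\gamma_n|\lesssim\varepsilon^{0.8}R_n\ \text{ for }|k|>L_n/2. \tag{5.7}
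$$

**Step 2: the growth rate.** On $\Omega_n$, define $e_n$ by
$$
\gamma(f,f)=\alpha_n+\big(\gamma_{n-1}-\gamma_{n-1}(0)\big)+\gamma_n+e_n. \tag{5.8}
$$
The terms of $e_n$ are indexed by pairs $i\le j$ and are of two kinds. Lemma 3.1 bounds both.

* If $j<n$ and $i\le n-2$, then
$$
[\gamma(f_i,f_j)-\gamma(f_i,f_j)(0)]\lesssim\varepsilon^{-6}Y_iY_j\,\kappa^{(n-1-i)/6}.
$$
* If $j\ge n$ and $(i,j)\ne(n,n)$, then
$$
[\gamma(f_i,f_j)]\lesssim\varepsilon^{-6}Y_iY_j\,\kappa^{(j-\min(i,n))/4}.
$$

In each case the integer in the exponent is some $\ell\ge1$, and each value $\ell$ occurs for $O(\ell)$ pairs. By (5.3),
$$
\int\sup_{\Omega_n}[e_n]\lesssim\varepsilon^{-9.1}\kappa^{1/6}\le\varepsilon^{20}. \tag{5.9}
$$
Lemma 3.1 gives in the same way
$$
\int\sup_{S_n}[\gamma_{n-1}-\gamma_{n-1}(0)]+\int|\alpha_{n+1}-\alpha_n-\gamma_n(0)|\lesssim\varepsilon^{20}. \tag{5.10}
$$

For $|k|\le1$, (5.4) gives $\nu(f)\lesssim\sum_lY_lL_l$. Its time integral is $O(t_0^{1/2}\varepsilon^{-1.6})=O(\varepsilon)$. Therefore $\int|g-\alpha_n|\lesssim\varepsilon^{0.7}$ on $S_n$ for $n\ge1$, and so
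$$
b_n=(1+O(\varepsilon^{0.7}))\,A_n\,\chi(k/L_n). \tag{5.11}
$$
This improves the first half of (H1).

Combining (5.7), (5.11) and Lemma 4.1(c), we obtain
$$
\gamma_n(0)=c_0R_n1_{n\ge1}+O(\varepsilon^{1/2}R_n),\qquad\sup_k\gamma_n\le\gamma_n(0)+C\varepsilon^{1/2}R_n.
$$
The first relation and (5.10) give
$$
\frac{A_{n+1}}{A_n}=(1+O(\varepsilon^{0.4}))\,\frac{a_{n+1}}{a_n}\,e^{N_n}. \tag{5.12}
$$
The second relation, (5.7)–(5.9) and $\nu\ge0$ give, for $s\le t$ and $k\in\Omega_n$,
$$
\exp\int_s^tg\le2\frac{A_n(t)}{A_n(s)}\le4\frac{A_{n+1}(t)}{A_{n+1}(s)}.
$$
The last inequality uses (5.12) and the monotonicity of $N_n$. Each term of $W_n$ is a fixed function of $k$ times $A_n$ or $A_{n+1}$. Hence
$$
\exp\Big(\int_s^tg\Big)W_n(s)\le4W_n(t)\quad\text{on }\Omega_n. \tag{5.13}
$$

**Step 3: the recursion.** For $n\ge1$, (5.12) says that $R_{n+1}=(1+O(\varepsilon^{0.4}))\vartheta e^{2N_n}R_n$. Since $\dot N_n=c_0R_n$, this can be integrated:
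$$
N_{n+1}=(1+O(\varepsilon^{0.4}))\,\Psi(N_n),\qquad\frac{Y_{n+1}^2}{Y_n^2}=(1+O(\varepsilon^{0.4}))(2N_{n+1}+\vartheta). \tag{5.14}
$$
We have $\Psi(N_*+1)\ge e^2N_*$. So $N_n>N_*+1$ would contradict (H3) at index $n+1$. Hence
$$
N_n\le N_*+1,\qquad Y_{n+1}^2\le3N_*Y_n^2\qquad(n\ge1). \tag{5.15}
$$
Also $Y_1=(1+O(\varepsilon^{0.4}))Y_0$ by (5.12). This improves (H3). Together with (5.12), it improves both sides of (H2) by at least a factor $2$.

**Step 4: the source.** We claim that, uniformly in $n$,
$$
\int\sup_{\Omega_n}\frac{Q}{e^{-|k|}W_n}\lesssim\varepsilon^{0.2}. \tag{5.16}
$$
By (2.2) and (5.4),
$$
\mathcal T(f,f,f)\lesssim e^{-|k|}\sum_{i,j,l}\mathcal T(U_i,U_j,U_l).
$$

*(i) Three equal indices $l\le n$.* Expand $U_l=A_l\bar\Theta_l+V_l$.

Consider first three beam factors, from layers whose largest index is $j$. By Lemma 4.1(a), their contribution is supported in $L_l\Sigma_{h_{j+1}}$. Bounding the middle indicator by $1$ leaves a $\Gamma^-$ integral. So Lemma 4.1(b) bounds these terms by
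$$
C\varepsilon^{0.8}R_lA_l\big(\varepsilon^{-1/2}\Theta_l+\kappa^2B_l\big).
$$

Next consider two beam factors and one factor $V_l$. The argument $k'$ of $V_l$ satisfies $|k'|\ge|k|-6L_l$, so $V_l(k')\lesssim\beta_lB_l(k)$. In the exceptional case of Lemma 4.1(b) we have $|k'|>L_l/2$, and therefore $V_l(k')\le\varepsilon^{0.4}\beta_l$. These terms are at most
$$
CR_l\beta_l\big(\varepsilon^{0.8}B_l+\varepsilon^{0.4}1_{|k|\le L_l/2}\big)=C\varepsilon^{0.4}R_lV_l.
$$

Terms with two or three factors $V_l$ are $O(\varepsilon^9Y_l^2\beta_lB_l)$, by Lemma 2.1(b) and (5.3). Altogether,
$$
\mathcal T(U_l,U_l,U_l)\lesssim\varepsilon^{0.3}R_l(A_l\Theta_l+V_l).
$$
On $\Omega_n$ we have $A_n\Theta_n+V_n\le W_n$. For $l<n$ we have there $\Theta_l=0$ and $V_l\le2\varepsilon^{99(n-1-l)}\beta_{n-1}$. By (5.3), the sum over $l\le n$ contributes $O(\varepsilon^{0.2})$ to (5.16).

*(ii) All other triples.* Order the indices as $i\le j\le l$. Then $i<l$ or $l>n$. Lemma 2.1(b) bounds the term by $CY_iY_jD$, where
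$$
D=\kappa^{m(l-i)}A_l\min(1,L_l/|k|)\,B_i.
$$
We show, using (H2), that
$$
D\lesssim\varepsilon^42^{-|i-n|-|l-n|}W_n\quad\text{on }\Omega_n. \tag{5.17}
$$

If $l<n$, then $D\le\kappa^{m(l-i-1)}\varepsilon^{99(n-l)-10}\beta_{n-1}$.

If $l=n$, apply the inequality $x^{-1}\le\varepsilon^{14}+\varepsilon^{-42}x^{-4}$ with $x=\langle k/L_n\rangle$. This gives
$$
D\lesssim\kappa^{m(n-i-1)}\big(\varepsilon^4\beta_{n-1}+\varepsilon^{47}\beta_nB_n\big).
$$

If $l>n$, use $L_l/|k|\le2\kappa^{l-n}$ and $A_l\le(\varepsilon\kappa^m)^{-(l-n-1)}A_{n+1}$. This gives
$$
D\lesssim\varepsilon^{-9}(\kappa/\varepsilon)^{l-n}\,\kappa^{m(n-i)}\beta_nB_i.
$$
For $i\ge n$ we have $B_i\lesssim\kappa^{4(i-n)}B_n$ on $\Omega_n$. For $i<n$ we have $\kappa^m\beta_n\le\varepsilon^{-1}\beta_{n-1}$.

This proves (5.17). There are $l-i+1$ choices of $j$, so by (5.3) these triples contribute $O(\varepsilon^{0.9})$ to (5.16).

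*(iii) The quadratic term.* By (5.12), $\beta_0\gtrsim\varepsilon^{-110}$. So for $k\in\Omega_n$ with $|k|\le1$ we have $W_n\gtrsim2^n\varepsilon^{-100}$. For such $k$, Lemma 2.1(a) gives
$$
\Gamma^+(f,f)\lesssim\sum_{i\le j}Y_iY_j\min(1,\kappa^{j-n}),
$$
whose time integral is $O((n+1)^2\varepsilon^{-3.1})$.

For $|k|\ge1$ we have $W_0\gtrsim\varepsilon^{-100}B_0$, and Lemma 2.1(c) gives
$$
\Gamma^+(f,f)\lesssim e^{-|k|}B_0\sum_{i,j}Y_iY_jL_iL_j.
$$
Both contributions to (5.16) are $O(\varepsilon)$. This proves the claim.

Duhamel's formula for (5.1), with (5.2), (5.13) and (5.16), now gives
$$
|w|\lesssim\varepsilon^{0.2}e^{-|k|}W_n\quad\text{on }\Omega_n. \tag{5.18}
$$
This improves the second half of (H1).

**Step 5: derivatives when $d=2$.** Let $K=\varepsilon^{-3}$. By (2.3), (5.5), (5.6) and Lemmas 2.1(a) and 4.1(b),
$$
|Z\gamma_n|\lesssim KR_n\ \text{ everywhere},\qquad|Z\gamma_n|\lesssim K\varepsilon^{0.8}R_n\ \text{ for }|k|>L_n/2.
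$$
In dimension two, $\nu(f)$ does not depend on $k$. So (5.8)–(5.10) give
$$
\int\sup_{\Omega_n}|Zg|\lesssim K\varepsilon^{-0.1},\qquad\int\sup_{S_n}|Zg|\lesssim K\varepsilon^{0.7}.
$$
Differentiating the definition of $b$ then gives $|Zb|\lesssim(\varepsilon^{-2}+K\varepsilon^{0.7})A_n$ on $S_n$.

By (H4), $|Zf|$ is bounded by $K$ times the majorant in (5.4). Step 4 bounded $Q$ through that majorant alone. By (2.3), the estimate (5.16) therefore holds for $|ZQ|/K$ as well. Apply (5.2), (5.13) and (5.18) to
$$
\partial_tZw=g\,Zw+w\,Zg+ZQ.
$$
We obtain $|Zw|\lesssim K\varepsilon^{0.1}e^{-|k|}W_n$ on $\Omega_n$. This improves (H4).

**Step 6: continuity.** Fix a compact subinterval of $[0,T)$. In this step constants may depend on the solution and on the interval, but not on $n$ or $k$.

By (2.4), the $\alpha_n$ are uniformly bounded. So $\log A_n$ and $N_n$ are uniformly Lipschitz in time, and $e^{-|k|}W_n\ge c\rho$ on $\Omega_n$. Also $\partial_t|w|\le C\rho$ and $\|\partial_tb\|_X\le C$, and $\|\partial_tw\|_X\le C$ if $d=2$.

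The improved bounds on $[0,t_1]$ therefore imply (H1)–(H4) on a slightly longer interval. The hypotheses are also closed under limits in $t$. This proves the proposition. ∎

## 6. Proof of Theorem 1.1

All the estimates of Section 5 hold for $t<\min(T,t_0)$.

**The lifespan is finite.** Since $Y_1=(1+O(\varepsilon^{0.4}))Y_0$, (5.15) gives
$$
\tfrac12c_0R_0t\le N_1(t)\le N_*+1.
$$
But $R_0t_0=\varepsilon^{-0.1}$ is much larger than $N_*$. Hence $T<t_0\le\varepsilon$.

Each $\alpha_n$ is integrable on $[0,T)$. So $A_n$, $Y_n$ and $N_n$ have finite limits at $T$, and (5.14) holds there.

**Every generation is active at time $T$.** We claim that $N_n(T)\ge N_*-1$ for all $n\ge1$. Suppose this fails for some $n$.

We have $\Psi(N_*-1)\le e^{-2}N_*$. By convexity, $\Psi(N)\le N/7$ on $[0,N_*-1]$. Then (5.14) gives $N_{j+1}(T)\le N_j(T)/6$ for all $j\ge n$. Consequently $\sum_l\|Y_l\|_{L^2(0,T)}<\infty$.

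By Lemma 2.1(a), $|\alpha_j|\lesssim(\sum_lY_l)^2$ for every $j$, and the right-hand side is now integrable. So $A_j/a_j$ is bounded uniformly in $j$ and $t<T$. By (H1), $f/\rho$ is bounded on $[0,T)$. This contradicts Proposition 2.2 and proves the claim.

**The profile.** Define $\sigma$ by $\kappa^{-2\sigma}=N_*$. Then $\sigma>0$, and $\sigma\to0$ as $\varepsilon\to0$. For $n\geq1$, the claim, (5.14) and (5.15) give
$$
Y_{n+1}(T)^2\ge N_*Y_n(T)^2,\qquad Y_{n+1}(t)^2\le N_*^2Y_n(t)^2.
$$
Therefore
$$
Y_n(T)\ge c_\varepsilon L_n^{-\sigma},\qquad Y_n(t)\le C_\varepsilon L_n^{-2\sigma}. \tag{6.1}
$$

By (H1), (5.3) and (5.11), we have $f\lesssim A_n$ on $\Omega_n$ and $f\lesssim A_0B_0e^{-|k|}$ on $\Omega_0$. Moreover,
$$
f=(1+O(\varepsilon^{1/2}))A_n\quad\text{on }L_nS',\ n\ge1. \tag{6.2}
$$
For each $k\ne0$, both $g$ and $Q$ are integrable on $[0,T)$. So $f(t,k)$ converges as $t\to T$. The two bounds in part 2 now follow from (6.1). Convergence in $L^1$ follows by dominated convergence, since $m+2\sigma<d$.

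**Divergence of the norms.** By (6.2), for every $n\ge1$,
$$
\liminf_{t\to T}\int_{|k|\le1}f(t)^{d/m}\,dk\gtrsim\varepsilon^mL_n^dA_n(T)^{d/m}=\varepsilon^mY_n(T)^{d/m}.
$$
By (6.1), the right-hand side tends to infinity with $n$. Hölder's inequality on the unit ball then gives part 1 for every $r\ge d/m$.

**Anisotropy.** By (6.2), the mass in $S_n$ is at least $c\,\varepsilon^mA_nL_n^d$. By (H1) and (5.3), the rest of the shell $L_n/2<|k|<3L_n$ carries mass
$$
O\big((\varepsilon^{m+1/2}+\varepsilon^9)A_nL_n^d\big).
$$
This proves part 3 and completes the proof. ∎

## References

1. I. Ampatzoglou, T. Léger, *On the optimal local well-posedness of the wave kinetic equation in $L^r$*, arXiv:2511.15587.
2. M. Briant, A. Einav, *On the Cauchy problem for the homogeneous Boltzmann–Nordheim equation for bosons: local existence, uniqueness and creation of moments*, J. Stat. Phys. 163 (2016).
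3. S. Cai, X. Lu, *The spatially homogeneous Boltzmann equation for Bose–Einstein particles: rate of strong convergence to equilibrium*, J. Stat. Phys. 175 (2019).
4. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, arXiv:2309.08495.
5. M. Escobedo, J. J. L. Velázquez, *Finite time blow-up and condensation for the bosonic Nordheim equation*, Invent. Math. 200 (2015).
6. M. Escobedo, J. J. L. Velázquez, *On the blow up and condensation of supercritical solutions of the Nordheim equation for bosons*, Comm. Math. Phys. 330 (2014).
7. M. Escobedo, J. J. L. Velázquez, *On the theory of weak turbulence for the nonlinear Schrödinger equation*, Mem. Amer. Math. Soc. 238 (2015).
8. P. Germain, A. D. Ionescu, M.-B. Tran, *Optimal local well-posedness theory for the kinetic wave equation*, arXiv:1711.05587.
9. R. Lacaze, P. Lallemand, Y. Pomeau, S. Rica, *Dynamical formation of a Bose–Einstein condensate*, Physica D 152–153 (2001).
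10. W. Li, X. Lu, *Global existence of solutions of the Boltzmann equation for Bose–Einstein particles with anisotropic initial data*, arXiv:1706.06235.
11. X. Lu, *The Boltzmann equation for Bose–Einstein particles: condensation in finite time*, J. Stat. Phys. 150 (2013).
12. S. Luo, J.-G. Liu, *Bose–Einstein condensation without an initial low-energy concentration assumption*, arXiv:2609.01436; and *Condensation and non-condensation in the quasilinear 4-wave kinetic equation*, arXiv:2610.25207.
13. B. V. Semisalov, V. N. Grebenev, S. B. Medvedev, S. V. Nazarenko, *Numerical analysis of a self-similar turbulent flow in Bose–Einstein condensates*, arXiv:2104.14591.
14. G. Staffilani, M.-B. Tran, *Condensation and non-condensation times for 4-wave kinetic equations*, arXiv:2407.18533.
15. G. Staffilani, M.-B. Tran, *Formation of condensations for non-radial solutions to 3-wave kinetic equations*, arXiv:2503.17066.
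16. G. Staffilani, M.-B. Tran, *Evolution of finite temperature Bose–Einstein condensates: some rigorous studies on condensate growth*, arXiv:2512.19525.
17. T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016).
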